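\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[bottom=1.5in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Mp}{\mathcal{M}^{+}}
\newcommand{\Mm}{\mathcal{M}^{-}}
\newcommand{\Pp}{\mathcal{P}^{+}}
\newcommand{\Pm}{\mathcal{P}^{-}}
\newcommand{\p}{\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\uu}{\underline{u}}
\newcommand{\bu}{\overline{u}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{Fully nonlinear transmission problems\\ with many interfaces and junctions}
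\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.}
We study fully nonlinear parabolic and elliptic equations with discontinuous operators, without any convexity assumption. We prove that viscosity solutions are $C^{1,\alpha}$ when the operator is merely measurable in two of the independent variables. The number two is optimal. As a consequence, transmission problems with several moving interfaces satisfy piecewise $C^{1,\alpha}$ estimates that do not depend on the distances between the interfaces. We also prove the comparison principle for operators that depend measurably on two variables, and for operators that are piecewise constant on an arbitrary polyhedral partition.

\section{Introduction}

This paper concerns the regularity and uniqueness of viscosity solutions to
\begin{equation}\label{eq:main}
\p_t u-F(D^2u,x,t)=f\quad\text{ in } \C_1:=B_1\times(-1,0]\subset\R^{n+1},\qquad n\geq 2,
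\end{equation}
when $F$ is discontinuous in $(x,t)$. The model is a medium made of several phases, each with its own operator. If the phases are layered, one is led to the transmission problem
\begin{equation}\label{eq:trans}
\begin{cases}
\p_t u-F_j(D^2u,x,t)=f & \text{ in } \Omega_j,\quad j=0,\dots,m,\\
u_\nu^+-u_\nu^-=g_j & \text{ on } \Gamma_j,\quad j=1,\dots,m.
\end{cases}
\end{equation}
The interfaces are the graphs $\Gamma_j:=\{x_n=\psi_j(x',t)\}$ of functions $\psi_1<\dots<\psi_m$, and the layers are $\Omega_j:=\C_1\cap\{\psi_j<x_n<\psi_{j+1}\}$, with $\psi_0=-\infty$ and $\psi_{m+1}=+\infty$. The spatial unit normal $\nu$ points upwards, and $u_\nu^\pm$ are the normal derivatives from above and from below.

By an \emph{operator} we always mean a function $F(M,X)$, measurable in $X=(x,t)$, such that $F(0,\cdot)$ is bounded and
\[
\Mm(M-N)\leq F(M,X)-F(N,X)\leq \Mp(M-N)
\]
for all symmetric matrices $M,N$. Here $\mathcal{M}^\pm$ are the Pucci operators with fixed constants $0<\lambda\leq\Lambda$.

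The viscosity theory of transmission problems is recent. De Silva, Ferrari, and Salsa \cite{DFS} treated a flat interface, which appears when a two-phase free boundary problem is linearized. Soria-Carro and Stinga \cite{SS} obtained piecewise $C^{1,\alpha}$ estimates for a $C^{1,\alpha}$ interface, and Jesus and Soria-Carro \cite{JS} did so for parabolic equations. Nonlinear oblique conditions \cite{E1,E2} and the dynamic condition coming from the Stefan problem \cite{FGJ} have since been studied on flat interfaces. All these works deal with one interface. The usual route to the gradient estimate is to control the trace of $u$ on a flat interface and then to use the Dirichlet problem on each side. This argument degenerates when a phase is thin, and it does not apply where three phases meet.

For linear equations these situations are well understood. Gradient estimates in divergence form are known for laminates \cite{CKV}, and for composites whose interfaces are arbitrarily close, by the theorems of Li and Vogelius \cite{LV} and Li and Nirenberg \cite{LN}. In nondivergence form, Dong and Krylov \cite{DK} allow coefficients that are measurable in two variables. Bass and Pardoux \cite{BP} proved uniqueness for coefficients that are constant on polyhedra; see also \cite{CEF,K04}. Linearity is essential in these works.

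For nonconvex operators, the $C^{1,\alpha}$ estimates of Caffarelli \cite{Ca} and Wang \cite{W} require $F$ to have small oscillation in the space variables. The general uniqueness theorems \cite{IL,JSw,K14,K17} require leading coefficients that are H\"older continuous in $x$, with exponent not much below $1/2$. In the presence of jumps, comparison has been proved for one flat interface \cite{DFS,SS,JS,E1}.

Our goal is a theory that allows thin phases, infinitely many phases, and junctions. The regularity theorem uses the following condition.

\begin{Definition}\label{def:planar}
An operator $F$ is \emph{$\delta$-planar below the scale $r_0\leq 1/4$} if the following holds for every $X_0\in\C_{1/2}$ and $r\leq r_0$. There are orthonormal space coordinates, a choice
\[
z=(x_n,t)\qquad\text{or}\qquad z=(x_{n-1},x_n),
\]
and operators $F^\pm(M,z)$ such that $F^-\leq F\leq F^+$ in $\C_r(X_0)$ and
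\begin{equation}\label{eq:beta}
F^+(M,z)-F^-(M,z)\leq\beta(z)|M|,\qquad \fint_{\C_r(X_0)}\beta\leq\delta,
\end{equation}
for some function $\beta\geq0$.
\end{Definition}

We measure the source term by
\[
[f]_\alpha:=\sup_{\C_r(X_0)\subset\C_1} r^{1-\alpha}\Big(\fint_{\C_r(X_0)}|f|^{n+1}\Big)^{\frac1{n+1}}.
\]
An exponent $p>n+2$ is fixed throughout, and solutions of \eqref{eq:main} are $L^p$-viscosity solutions; see Section~\ref{sec:visc}. We now state the main results.

\begin{Theorem}[$C^{1,\alpha}$ regularity]\label{thm:reg}
There is $\bar\alpha\in(0,1)$, depending only on $n$, $\lambda$, and $\Lambda$, such that for each $0<\alpha<\bar\alpha$ the following holds with some $\delta=\delta(n,\lambda,\Lambda,\alpha)>0$. Let $F$ be $\delta$-planar below the scale $r_0$, with $F(0,\cdot)=0$, and let $f\in L^p(\C_1)$. Then every bounded viscosity solution to \eqref{eq:main} satisfies
\[
\|u\|_{C^{1,\alpha}(\overline\C_{1/2})}\leq C\big(\|u\|_{L^\infty(\C_1)}+[f]_\alpha\big),
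\]
where $C$ depends only on $n$, $\lambda$, $\Lambda$, $\alpha$, and $r_0$.
\end{Theorem}

In particular, the gradient is H\"older continuous for \emph{every} measurable operator of the form $F(M,x_n,t)$ or $F(M,x_{n-1},x_n)$, and uniformly continuous dependence on the other variables may be added. The theorem also covers several phases that meet along a $C^1$ edge of codimension two, at arbitrary angles.

It fails with three measurable variables, even for linear equations. Safonov \cite{Sa} and Silvestre \cite{Si} constructed solutions that are not Lipschitz, with coefficients depending on $(x_1,x_2,x_3)$ and on $(x_1,x_2,t)$, respectively.

\begin{Theorem}[Estimates independent of the distance between interfaces]\label{thm:layers}
Let $0<\alpha<\bar\alpha$, $\|\psi_j\|_{C^{1,\alpha}}\leq L$, and $g_j\in C^{0,\alpha}(\Gamma_j)$. Let $f$ be bounded, and continuous in each $\Omega_j$. Assume that $F_j(0,\cdot)=0$ and
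\[
|F_j(M,X)-F_j(M,\tilde X)|\leq\omega\big(d_p(X,\tilde X)\big)|M|
\]
for a modulus of continuity $\omega$. If $u$ is a bounded viscosity solution to \eqref{eq:trans}, then for each $j$ the restriction of $u$ to $\Omega_j\cap\C_{1/2}$ has an extension $u_j$ with
\[
\|u_j\|_{C^{1,\alpha}(\overline\C_{1/2})}\leq C\Big(\|u\|_{L^\infty(\C_1)}+[f]_\alpha+\sum_{i=1}^m\|g_i\|_{C^{0,\alpha}(\Gamma_i)}\Big),
\]
where $C$ depends only on $n$, $\lambda$, $\Lambda$, $\alpha$, $m$, $L$, and $\omega$. If the $F_j$ do not depend on $X$, then a solution $u\in C(\overline\C_1)$ is determined by its values on $\p_p\C_1$.
\end{Theorem}

For $m=1$ and constant coefficients, this estimate is the main result of \cite{JS}, apart from the value of $\bar\alpha$. For $m\geq2$ it is a fully nonlinear counterpart of the Li--Vogelius theorem for the transmission law in \eqref{eq:trans}. The exponent of the interfaces is retained, however close they are.

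\begin{Theorem}[Comparison principle]\label{thm:comp}
Let $\Omega\subset\R^n$ be bounded and open, and let $\mathcal{Q}=\Omega\times(0,T]$. Assume that near each point of $\mathcal{Q}$, in suitable orthonormal space coordinates, the operator $F$ satisfies one of the following:
\begin{itemize}
\item[$(a)$] $F=F(M,x_n,t)$;
\item[$(b)$] $F=F(M,x_{n-1},x_n)$;
\item[$(c)$] $F=F(M,x)$ is constant in $x$ on each component of the complement of finitely many hyperplanes.
\end{itemize}
Let $f\in L^p(\mathcal{Q})$, and let $u,v\in C(\overline{\mathcal{Q}})$ be a viscosity subsolution and a viscosity supersolution to $\p_tu-F(D^2u,X)=f$. Then $u-v\in\underline{\mathcal{S}}(0)$. In particular, if $u\leq v$ on $\p_p\mathcal{Q}$, then $u\leq v$ in $\mathcal{Q}$.
\end{Theorem}

Theorems~\ref{thm:reg} and \ref{thm:comp} also hold for elliptic equations, with $t$ omitted. Existence is known for measurable operators \cite{CKLS}, so in cases $(a)$--$(c)$ the Dirichlet problem in a smooth domain is well posed. Case $(b)$ is false with three space variables, by Nadirashvili's example \cite{Na}.

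Case $(c)$ contains all finite polyhedral partitions, with junctions of every codimension, and extends the Bass--Pardoux theorem to fully nonlinear equations. It does not follow from the linear theory: a single point of discontinuity is harmless for a linear equation \cite{CEF}, but it can destroy uniqueness for a nonlinear one (Remark~\ref{rem:point}).

The main tool is a reduction principle (Theorem~\ref{thm:red}). If an operator does not depend on some of the variables, then comparison follows from comparison for equations in the remaining ones. Regularizing in the invariant directions is a familiar device \cite{DFS,JS,BC}, modeled on Jensen's work \cite{Je}. The new point is that each slice of the regularized function satisfies a lower-dimensional inequality. This gives comparison up to a large bounded error, which is then removed by looking at a generic contact point.

We prove the principle for sequences of operators. This is needed because measurable operators are not compact, so Caffarelli's method cannot be applied by passing to a limit equation. For polyhedra, the principle leaves only isolated vertices to be treated, and we remove them by a sliding argument based on dilations.

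The rest of this section fixes the notation. Section~\ref{Sec:red} contains the reduction principle, and Section~\ref{Sec:two} the facts about equations in two variables to which it is applied. We prove Theorem~\ref{thm:reg} in Section~\ref{Sec:reg}, Theorem~\ref{thm:comp} in Section~\ref{Sec:comp}, and Theorem~\ref{thm:layers} in Section~\ref{Sec:layers}.

\subsection{Notation and parabolic spaces}

We write $\C_r(X_0)=B_r(x_0)\times(t_0-r^2,t_0]$ and $\C_r=\C_r(0)$, and $\p_p$ denotes the parabolic boundary. H\"older spaces are taken with respect to
\[
d_p(X,\tilde X)=(|x-\tilde x|^2+|t-\tilde t|)^{1/2}.
\]
The $C^{1,\alpha}$ norm controls $\nabla u$ in $C^{0,\alpha}$ and $u$ in $C^{(1+\alpha)/2}$ with respect to $t$. \emph{Affine} functions depend on $x$ only. A \emph{quadratic polynomial} is a polynomial of degree at most two in $x$ plus a multiple of $t$.

We often divide the coordinates $x_1,\dots,x_n,t$ into two groups, $X=(y,z)$, where $z$ contains at least one space variable. We denote by $y_s$ and $z_s$ the space variables in each group. The \emph{$r$-box} of the group $y$ is $\{|y_s|\leq r,\ |t|\leq r^2\}$, and
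\[
\pi_r(y):=|y_s|^2+t^2/r^2.
\]
The terms involving $t$ are omitted if $t$ is not in the group. The same notation is used for $z$. Note that $\pi_r\geq r^2$ on the boundary of the box, and that $|D^2\pi_r|+|\p_t\pi_r|\leq C$ inside it.

Elliptic equations are included by allowing the variable $t$ to be absent. The proofs are unchanged, with balls in place of cylinders.

\subsection{Viscosity solutions and the Pucci class}\label{sec:visc}

Set $F[\varphi]:=F(D^2\varphi,X)-\p_t\varphi$ and $\mathcal{P}^\pm\varphi:=\mathcal{M}^\pm(D^2\varphi)-\p_t\varphi$. Then
\begin{equation}\label{eq:ell}
\Pm\psi\leq F[\varphi+\psi]-F[\varphi]\leq\Pp\psi.
\end{equation}

\begin{Definition}
A continuous function $u$ satisfies $F[u]\geq g$ in the viscosity sense if
\[
\operatorname*{ess\,lim\,sup}_{X\to X_0}\,(F[\varphi]-g)(X)\geq0
\]
whenever $\varphi\in W^{2,1}_{p,\rm loc}$ and $u-\varphi$ has a local maximum at $X_0$. The inequality $F[u]\leq g$ is defined symmetrically. A solution of \eqref{eq:main} satisfies both with $g=-f$.
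\end{Definition}

As usual, the inequality then also holds at maxima that are only backward in time. We write $u\in\underline{\mathcal{S}}(0)$ if $\Pp u\geq0$, and $u\in\mathcal{S}(0)$ if in addition $\Pm u\leq 0$.

For \eqref{eq:trans} we use the definition in \cite{JS}. A subsolution is a viscosity subsolution in each $\Omega_j$ such that $\varphi_\nu^+-\varphi_\nu^-\geq g_j$ whenever $\varphi$ touches it from above at a point of $\Gamma_j$. Here $\varphi$ is continuous, and $C^1$ in $x$ up to $\Gamma_j$ from each side. Supersolutions are defined by reversing the inequalities.

We use the following standard facts; see \cite{CC,CCKS,CKS,W}.
\begin{itemize}
\item[(V1)] If $F$ and $g$ are continuous, smooth test functions suffice. If $F_k[u_k]\geq g$, $u_k\to u$ locally uniformly, and $F_k[\varphi]\to F[\varphi]$ in $L^p_{\rm loc}$ for all test functions $\varphi$, then $F[u]\geq g$.
\item[(V2)] For $e\in L^p(\C_r)$ there is $\phi\in W^{2,1}_{p,\rm loc}(\C_r)\cap C(\overline\C_r)$ with $\Pp\phi=-|e|$, $\phi=0$ on $\p_p\C_r$, and
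\[
0\leq\phi\leq Cr^2\Big(\fint_{\C_r}|e|^{n+1}\Big)^{\frac1{n+1}}.
\]
In the elliptic case the exponent $n+1$ can be replaced by $n$.
\item[(V3)] (ABP--Krylov--Tso.) Let $\Pp w\geq-K$ in $\C_r$, with $w\leq0$ on $\p_p\C_r$ and $w>0$ somewhere. Then the set of points where an affine function touches $w$ from above, backward in time, has positive measure.
\item[(V4)] (Krylov--Safonov.) The weak Harnack inequality holds for the Pucci class. Functions in $\mathcal{S}(0)$ satisfy the Harnack inequality and the strong maximum principle, and have interior $C^{0,\alpha_0}$ estimates with $\alpha_0=\alpha_0(n,\lambda,\Lambda)\in(0,1)$.
\end{itemize}

\section{A reduction principle}\label{Sec:red}

\begin{Definition}\label{def:cp}
Let $F_k^\pm$ be operators with $F_k^\pm(0,\cdot)$ uniformly bounded. The sequence $(F_k^+,F_k^-)$ has the \emph{comparison property} if the following holds in every open subset of its domain and for all $a,b\in\R$. Whenever
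\[
F_k^+[u_k]\geq a\quad\text{and}\quad F_k^-[v_k]\leq b\quad\text{ for large } k,
\]
and $u_k\to u$, $v_k\to v$ locally uniformly, we have $\Pp(u-v)\geq a-b$. An operator $F$ has the comparison property if the constant sequence $(F,F)$ does.
\end{Definition}

\begin{Remark}\label{rem:cp}
The property is local. To verify it, it suffices to show that, when $a=b$, the function $u-v$ satisfies the weak maximum principle in small cylinders, or balls, about each point. Indeed, suppose that a smooth $\psi$ with $\Pp\psi<a-b$ touches $u-v$ strictly from above. By \eqref{eq:ell}, $F_k^-[v_k+\psi]\leq a$ near the contact point, and $u-(v+\psi)$ violates the maximum principle. For a single operator, it is enough to consider constant sequences $u_k$ and $v_k$, by (V1).
\end{Remark}

Suppose that $F$ does not depend on $y$, and let $Q$ be a quadratic polynomial. If $h$ depends only on $z$, so does $F[Q+h]$. Thus $h\mapsto F[Q+h]$ defines an equation in the variables $z$, with the same ellipticity constants. We call it a \emph{reduced operator}. It is parabolic if $t$ belongs to $z$, and elliptic otherwise.

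\begin{Theorem}[Reduction principle]\label{thm:red}
Let $F_k^\pm$ be independent of $y$. Assume that, for every quadratic polynomial $Q$, the sequence of reduced operators $h\mapsto F_k^\pm[Q+h]$ has the comparison property. Then $(F_k^+,F_k^-)$ has the comparison property.
\end{Theorem}

The proof uses two lemmas, both of which have obvious versions for supersolutions.

\begin{Lemma}[Slices]\label{lem:slice}
Let $F$ be independent of $y$, and let $F[u]\geq a$. Let $Q$ be a quadratic polynomial, and let $q(y)$ be smooth with $|D^2q|+|\p_tq|\leq\eta$. Set
\[
U(z):=\max_{y\in Y}\,\{u(y,z)-Q(y,z)-q(y)\},
\]
where $Y$ is a closed box or ball. Assume that, for each $z$ in an open set $D$, the maximum is attained in the interior of $Y$, or on its top if $t$ belongs to $y$. Then $F[Q+U]\geq a-C\eta$ in $D$, with $C=C(n,\Lambda)$.
\end{Lemma}

\begin{proof}
Let a test function $h$ touch $U$ from above at $z_0$, and let $y_0$ be such a maximum point for $z_0$. Then $Q+q+h$ is a test function of $X$ that touches $u$ from above at $(y_0,z_0)$. By \eqref{eq:ell}, $F[Q+q+h]\leq F[Q+h]+C\eta$. The right-hand side depends only on $z$, so its essential upper limit at $z_0$ is at least $a$.
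\end{proof}

\begin{Lemma}[Expansions almost everywhere]\label{lem:jets}
Let $\Pp u\geq-K$. For almost every $X_0$ there is a quadratic polynomial $Q$, with $Q(X_0)=u(X_0)$, such that
\[
u(X)\leq Q(X)+o\big(d_p(X,X_0)^2\big)\quad\text{ as } X\to X_0,
\]
and equality holds along a set of density one at $X_0$.
\end{Lemma}

\begin{proof}
We work in a small cylinder. For $j\geq1$, let $E_j(x,t)$ be the infimum of $P(x,t)$ over all functions $P=\ell(x)+j(|x|^2-t)$, with $\ell$ affine, that lie above $u$ up to time $t$. Then $E_j\geq u$. By the one-sided $W^{2,\vep}$ estimate for subsolutions \cite{W,Da}, the sets $A_j:=\{E_j=u\}$ cover almost every point.

The function $E_j-j(|x|^2-t)$ is concave in $x$ and nondecreasing in $t$. By Krylov's parabolic version of Alexandrov's theorem \cite[Appendix~2]{K87}, $E_j$ has a second order parabolic expansion almost everywhere. Take for $X_0$ a density point of $A_j$ where this expansion exists, and for $Q$ the Taylor polynomial of $E_j$.
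\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Let $u_k$, $v_k$, $u$, $v$, $a$, and $b$ be as in Definition~\ref{def:cp}. Near a given point, define
\[
u^\vep(y,z):=\max_{\tilde y}\Big\{u(\tilde y,z)-\frac{|\tilde y-y|^2}{\vep}\Big\},\qquad
v_\vep(y,z):=\min_{\tilde y}\Big\{v(\tilde y,z)+\frac{|\tilde y-y|^2}{\vep}\Big\}.
\]
The norm is Euclidean, and $\tilde y$ ranges over a fixed small closed ball. Define $u_k^\vep$ and $v_{k,\vep}$ in the same way. For small $\vep$, the extrema are attained in the interior of the ball. Since the operators are invariant under translations in $y$,
\[
F_k^+[u_k^\vep]\geq a\quad\text{and}\quad F_k^-[v_{k,\vep}]\leq b.
\]
Hence Lemma~\ref{lem:jets} applies to the limits $u^\vep$ and $-v_\vep$. The function $w:=u^\vep-v_\vep$ tends to $u-v$ locally uniformly as $\vep\to0$, so it suffices to prove that $\Pp w\geq a-b$ for fixed $\vep$.

\medskip
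\noindent\textbf{Step 1.} \emph{We have $\Pp w\geq-K_\vep$ for some constant $K_\vep$.}

Fix $y_0$. By Lemma~\ref{lem:slice} with $Q=0$ and $q=|y-y_0|^2/\vep$, the slices satisfy
\[
F_k^+[u_k^\vep(y_0,\cdot)]\geq a-C/\vep,\qquad F_k^-[v_{k,\vep}(y_0,\cdot)]\leq b+C/\vep.
\]
The comparison property of the reduced operators gives $\Pp w(y_0,\cdot)\geq a-b-C/\vep$ in the variables $z$. In the variables $y$, the function $w$ is semiconvex and Lipschitz, with constants at most $C/\vep$.

Let a smooth $\varphi$ touch $w$ from above. Restricting the supremum that defines $\Mp$ to block diagonal matrices, we have
\[
\Mp(D^2\varphi)\geq\Mp(D^2_{z_s}\varphi)+\Mp(D^2_{y_s}\varphi).
\]
If $t$ belongs to $z$, the term $\p_t\varphi$ is part of the inequality for the slice. If it belongs to $y$, then $|\p_t\varphi|\leq C/\vep$. In both cases $\Pp\varphi\geq-K_\vep$ at the contact point.

\medskip
\noindent\textbf{Step 2.} \emph{Choice of a contact point.}

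Suppose that $\Pp w\geq a-b$ fails. Then there is a quadratic polynomial $\varphi$, with
\[
\sigma:=a-b-\Pp\varphi>0,
\]
that touches $w$ strictly from above in a backward cylinder. By Step~1 and (V3), applied to $w-\varphi$ plus a small constant, $w-\varphi$ is touched from above by an affine function at every point of a set of positive measure.

Choose a point of this set where Lemma~\ref{lem:jets} holds for both $u^\vep$ and $-v_\vep$, and take it as the origin. We obtain quadratic polynomials $Q_1$ and $Q_2$ with
\begin{equation}\label{eq:jets}
u^\vep\leq Q_1+o(d_p^2),\qquad v_\vep\geq Q_2-o(d_p^2),
\end{equation}
with equality at the origin and along a set of density one. Along this set and for $t\leq 0$, the polynomial $Q_1-Q_2-\varphi$ lies below an affine function, up to $o(d_p^2)$, and agrees with it at the origin. It follows that $D^2(Q_1-Q_2)\leq D^2\varphi$ and $\p_t(Q_1-Q_2)\geq\p_t\varphi$. Therefore,
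\begin{equation}\label{eq:order}
\Pp(Q_1-Q_2)\leq a-b-\sigma.
\end{equation}

\noindent\textbf{Step 3.} \emph{Conclusion.}

Fix $\eta>0$. For $y$, $\tilde y$, and $z$ in their $r$-boxes, consider
\[
\Psi(y,\tilde y,z):=(u^\vep-Q_1)(y,z)-(v_\vep-Q_2)(\tilde y,z)-\eta\big(\pi_r(y)+\pi_r(\tilde y)+\pi_r(z)\big).
\]
This function vanishes at the origin. By \eqref{eq:jets}, it is at most $o(r^2)-\eta r^2$ on the boundary. So for small $r$ all its maximum points are interior. Let $z^*$ be the last component of one of them, and set
\[
U_k(z):=\max_y\{u_k^\vep-Q_1-\eta\pi_r(y)\},\qquad V_k(z):=\min_y\{v_{k,\vep}-Q_2+\eta\pi_r(y)\}.
\]
For $z$ near $z^*$ and $k$ large, these extrema are interior. By Lemma~\ref{lem:slice}, \eqref{eq:ell}, and \eqref{eq:order},
\[
F_k^+[Q_1+U_k]\geq a-C\eta
\]
and
\[
F_k^-[Q_1+V_k]\leq b+C\eta+\Pp(Q_1-Q_2)\leq a-\sigma+C\eta.
\]
We now use the comparison property of the reduced operators associated with $Q_1$. The limits $U$ and $V$ satisfy $\Pp(U-V)\geq\sigma-C\eta$ near $z^*$. But $U-V-\eta\pi_r(z)$ has a maximum at $z^*$, so $\sigma\leq C\eta$. This is a contradiction for small $\eta$.
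\end{proof}

\section{Equations in two variables}\label{Sec:two}

In this section, $z=(x_n,t)$ or $z=(x_{n-1},x_n)$. Set
\[
D_r:=\{|z_s|<r,\ -r^2<t\leq0\},
\]
which is a rectangle in the first case and a disc in the second. We write $W^q$ for $W^{2,1}_q(D_r)$ or $W^{2,q}(D_r)$, respectively, and
\[
\mathcal{E}(h,r):=\inf_{\ell\text{ affine}}\ \sup_{D_r}|h-\ell|.
\]
The aim is the following stability result.

\begin{Proposition}\label{prop:two}
Let $F_k^\pm=F_k^\pm(M,z)$ be operators with $F_k^\pm(0,\cdot)$ uniformly bounded. Assume that
\begin{equation}\label{eq:betak}
F_k^+-F_k^-\leq\beta_k(z)|M|,\qquad 0\leq\beta_k\leq C,\qquad \beta_k\to0\ \text{ in } L^1_{\rm loc}.
\end{equation}
Then $(F_k^+,F_k^-)$ has the comparison property.
\end{Proposition}

We first collect some classical facts, in the form that we need.

\begin{Lemma}\label{lem:planar}
Let $G$ be an operator in the variables $z$, with $|G(0,\cdot)|\leq K$.
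\begin{itemize}
\item[$(i)$] There is $q>2$, independent of $G$, such that for every smooth $\varphi$ the problem $G[h]=0$ a.e.\ in $D_r$, $h=\varphi$ on $\p_pD_r$, has a solution $h\in W^q$. Its norm is bounded in terms of $\lambda$, $\Lambda$, $r$, $K$, and $\varphi$.
\item[$(ii)$] If $G(0,\cdot)=0$, there are $\alpha_1\in(0,1)$ and $C$, depending only on $\lambda$ and $\Lambda$, such that this solution satisfies
\begin{equation}\label{eq:decay}
\mathcal{E}(h,\theta r)\leq C\theta^{1+\alpha_1}\mathcal{E}(h,r)\quad\text{ for } 0<\theta\leq1/2.
\end{equation}
\item[$(iii)$] If $U\in C(\overline D_r)$ satisfies $G[U]\geq0$ in the viscosity sense, and $h\in W^2$, then
\[
\max_{\overline D_r}(U-h)\leq\max_{\p_pD_r}(U-h)+C_r\|G[h]_+\|_{L^2(D_r)}.
\]
The symmetric statement holds for supersolutions.
\end{itemize}
\end{Lemma}

\begin{proof}
$(i)$ In the disc, put $N^\circ:=N_{11}-N_{22}+2iN_{12}$. By ellipticity, the relation $G(N,z)=0$ can be written as $\tr N=H(N^\circ,z)$. If $N$ and $\tilde N$ both satisfy it, the eigenvalues $e_1\geq e_2$ of $N-\tilde N$ obey
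\[
|e_1+e_2|\leq\kappa(e_1-e_2)=\kappa|N^\circ-\tilde N^\circ|,\qquad \kappa:=\frac{\Lambda-\lambda}{\Lambda+\lambda}<1.
\]
Thus $H$ is $\kappa$-Lipschitz in its first argument. For $h$ vanishing on the circle,
\[
\int|(D^2h)^\circ|^2=\int(\Delta h)^2-4\int\det D^2h\leq\int(\Delta h)^2.
\]
So the linear map $T:\Delta h\mapsto(D^2h)^\circ$ has norm at most one in $L^2$. It is bounded in $L^4$, and by interpolation $\kappa\|T\|<1$ in $L^q$ for some $q>2$. Hence $\zeta\mapsto H(T\zeta+(D^2\varphi)^\circ,z)-\Delta\varphi$ is a contraction in $L^q$, and its fixed point is $\Delta(h-\varphi)$.

In the rectangle, write the equation as $h_t-\Lambda h_{xx}=G(h_{xx},z)-\Lambda h_{xx}$. The right-hand side is $(\Lambda-\lambda)$-Lipschitz in $h_{xx}$. For zero boundary data, multiplication by $-h_{xx}$ gives $\Lambda\|h_{xx}\|_{L^2}\leq\|h_t-\Lambda h_{xx}\|_{L^2}$. The same interpolation and contraction argument applies.

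$(ii)$ For every affine $\ell$, the function $h-\ell$ is a strong solution of a linear uniformly elliptic or parabolic equation with measurable coefficients. Thus \eqref{eq:decay} is the interior $C^{1,\alpha_1}$ estimate of Nirenberg \cite{Ni} in the disc, and of Kruzhkov \cite{Kz} in the rectangle. These estimates extend to $W^2$ solutions by smoothing the coefficients.

$(iii)$ Take smooth functions $h_j\to h$ in $W^2$, and hence uniformly. The functions $e_j:=G[h_j]_+$ are bounded, and converge to $G[h]_+$ in $L^2$. In two variables, (V2) gives $\phi_j\in W^p_{\rm loc}$ with $\Pp\phi_j=-e_j$ and $0\leq\phi_j\leq C_r\|e_j\|_{L^2}$. By \eqref{eq:ell}, $G[h_j+\phi_j]\leq0$ a.e., and the inequality becomes strict after subtracting a small multiple of $|z_s|^2$. As $h_j+\phi_j$ is an admissible test function, $U-h_j-\phi_j$ attains its maximum on $\p_pD_r$. Let $j\to\infty$.
\end{proof}

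\begin{Lemma}\label{lem:between}
Let $F_k^\pm$ be as in Proposition~\ref{prop:two}, and let $G_k^\pm[h]:=F_k^\pm[Q+h]-a$, where $Q$ is a quadratic polynomial and $a\in\R$. Suppose that
\[
G_k^+[U_k]\geq0\geq G_k^-[V_k]\quad\text{ in } D_r,
\]
and that $U_k\to U$ and $V_k\to V$ uniformly on $\overline D_r$. Then for every $\eta>0$ there is $h\in C(\overline D_r)$ such that
\[
U\leq h\leq V+\max_{\p_pD_r}(U-V)+\eta.
\]
If $G_k^+[0]=0$ for all $k$, then $h$ satisfies \eqref{eq:decay}.
\end{Lemma}

\begin{proof}
Choose a smooth $\varphi$ with $U<\varphi<U+\eta$ on $\p_pD_r$. Let $h_k$ solve $G_k^+[h_k]=0$ with boundary values $\varphi$. The $h_k$ are bounded in $W^q$, so a subsequence converges uniformly to some $h$. By Lemma~\ref{lem:planar}$(iii)$, $U_k\leq h_k$ for large $k$. By \eqref{eq:betak},
\[
G_k^-[h_k]\geq-\beta_k\big(|D^2Q|+|D^2h_k|\big).
\]
Since $q>2$, the right-hand side tends to zero in $L^2$ by H\"older's inequality. Applying Lemma~\ref{lem:planar}$(iii)$ to $V_k$, we obtain
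\[
h_k-V_k\leq\max_{\p_pD_r}(\varphi-V_k)+o(1).
\]
Letting $k\to\infty$ gives the two inequalities. Estimate \eqref{eq:decay} is preserved under uniform limits.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:two}]
By Lemma~\ref{lem:between} with $\eta\to0$, and Remark~\ref{rem:cp}, every sequence of reduced operators has the comparison property. Now apply Theorem~\ref{thm:red}.
\end{proof}

\section{$C^{1,\alpha}$ regularity}\label{Sec:reg}

Set $\bar\alpha:=\min\{\alpha_0,\alpha_1\}$. Theorem~\ref{thm:reg} follows from a pointwise estimate. For use in Section~\ref{Sec:layers}, we state it for functions that are only close to a subsolution and to a supersolution at each scale.

\begin{Proposition}[Pointwise estimate]\label{prop:point}
Let $0<\alpha<\bar\alpha$. There are $\delta>0$ and $C$, depending only on $n$, $\lambda$, $\Lambda$, and $\alpha$, with the following property. Let $u$ be bounded in $\C_1$, and let $A\geq0$. Assume that for each $0<r\leq1$ there are:
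\begin{itemize}
\item[$(i)$] coordinates $z$ and operators $F^\pm(M,z)$ that satisfy \eqref{eq:beta} in $\C_r$, with $F^\pm(0,\cdot)=0$;
\item[$(ii)$] continuous functions $\uu$ and $\bu$ such that, in $\C_r$,
\[
F^+[\uu]\geq0\geq F^-[\bu]\quad\text{and}\quad|\uu-u|+|\bu-u|\leq Ar^{1+\alpha}.
\]
\end{itemize}
Then there is an affine function $\ell$ such that
\[
|\ell(0)|+|\nabla\ell|+\sup_{0<r\leq1}r^{-1-\alpha}\|u-\ell\|_{L^\infty(\C_r)}\leq C\big(\|u\|_{L^\infty(\C_1)}+A\big).
\]
\end{Proposition}

The proof iterates the next lemma.

\begin{Lemma}\label{lem:improve}
Let $0<\alpha<\bar\alpha$. There are $\delta,\rho\in(0,1)$ and $C_0$, depending only on $n$, $\lambda$, $\Lambda$, and $\alpha$, with the following property. If $|u|\leq1$ in $\C_1$, and $(i)$ and $(ii)$ hold for $r=1$ with $A=\delta$, then there is an affine $\ell$ such that
\[
|\ell(0)|+|\nabla\ell|\leq C_0\quad\text{and}\quad\|u-\ell\|_{L^\infty(\C_\rho)}\leq\rho^{1+\alpha}.
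\]
\end{Lemma}

\begin{proof}
Fix $\alpha'\in(\alpha,\bar\alpha)$. Let $u_k$, $\uu_k$, $\bu_k$, and $F_k^\pm$ satisfy the hypotheses with $\delta=\delta_k\to0$. After rotations and passing to a subsequence, the splitting $X=(y,z)$ does not depend on $k$. Since $F_k^+-F_k^-\leq\Mp-\Mm$, we may truncate $\beta_k$ so that \eqref{eq:betak} holds.

In a cylinder $\C_r(X_0)\subset\C_1$, apply the weak Harnack inequality to the nonnegative supersolutions
\[
\bu_k-\inf u_k+\delta_k\quad\text{and}\quad\sup u_k+\delta_k-\uu_k.
\]
The usual alternative gives
\[
\osc_{\C_{r/4}(X_0)}u_k\leq\mu\osc_{\C_r(X_0)}u_k+C\delta_k,\qquad \mu=\mu(n,\lambda,\Lambda)<1.
\]
Hence, along a subsequence, $u_k$, $\uu_k$, and $\bu_k$ converge locally uniformly in $\C_1$ to a continuous function $u\in\mathcal{S}(0)$ with $|u|\leq1$.

We will find an affine $\ell$ such that
\begin{equation}\label{eq:limit}
|\ell(0)|+|\nabla\ell|\leq C_0,\qquad\|u-\ell\|_{L^\infty(\C_r)}\leq C_0r^{1+\alpha'}\quad\text{ for } r\leq1/8,
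\end{equation}
where $C_0$ depends only on $n$, $\lambda$, $\Lambda$, and $\alpha'$. The lemma then follows by contradiction, if $\rho\leq1/8$ is chosen with $C_0\rho^{1+\alpha'}\leq\rho^{1+\alpha}/2$.

\medskip
\noindent\textbf{Step 1.} \emph{The variables $y$.}

Let $e$ be a small translation in the variables $y$. Then $F_k^+[\uu_k(\cdot+e)]\geq0$ and $F_k^-[\bu_k]\leq0$. By Proposition~\ref{prop:two}, $u(\cdot+e)-u\in\underline{\mathcal{S}}(0)$. Replacing $e$ by $-e$, we find that this difference belongs to $\mathcal{S}(0)$.

The iteration of H\"older estimates for difference quotients, as in \cite[Section~5.3]{CC} and \cite{W}, now shows that $\nabla_{y_s}u$ is bounded in $C^{0,\alpha_0}(\C_{1/2})$. If $t$ belongs to $y$, it also shows that $\p_tu$ is bounded in $\C_{1/2}$. With $\xi:=\nabla_{y_s}u(0)$ and $U_0(z):=u(0,z)$, we get $|\xi|\leq C$ and
\begin{equation}\label{eq:tang}
|u(y,z)-\xi\cdot y_s-U_0(z)|\leq C_1r^{1+\alpha_0}\quad\text{ in } \C_{2r},\quad r\leq1/8.
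\end{equation}

\noindent\textbf{Step 2.} \emph{The variables $z$.}

Fix $r\leq1/8$, and let $K:=(2C_1+1)r^{\alpha_0-1}$. For $z\in\overline D_r$, define
\begin{align*}
U_k(z)&:=\max_y\{\uu_k-\xi\cdot y_s-K\pi_r(y)\}+C_2K|z_s|^2,\\
V_k(z)&:=\min_y\{\bu_k-\xi\cdot y_s+K\pi_r(y)\}-C_2K|z_s|^2,
\end{align*}
where $y$ ranges over its $r$-box, restricted to $t\leq0$ if $t$ belongs to $y$. By \eqref{eq:tang}, for large $k$ the extrema are not attained where $\pi_r\geq r^2$. So Lemma~\ref{lem:slice} applies. For a suitable $C_2=C_2(n,\lambda,\Lambda)$, it gives
\[
F_k^+[U_k]\geq0\geq F_k^-[V_k]\quad\text{ in } D_r.
\]
By \eqref{eq:tang}, the limits of $U_k$ and $V_k$ are within $Cr^{1+\alpha_0}$ of $U_0$. Lemma~\ref{lem:between} therefore yields a function $h$ that satisfies \eqref{eq:decay} and $|h-U_0|\leq Cr^{1+\alpha_0}$ in $D_r$. Consequently,
\[
\mathcal{E}(U_0,\theta r)\leq C\theta^{1+\alpha_1}\mathcal{E}(U_0,r)+Cr^{1+\alpha_0}\quad\text{ for } \theta\leq1/2,\ r\leq1/8.
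\]
Fix $\theta$ with $C\theta^{1+\alpha_1}\leq\theta^{1+\alpha'}/2$. Since $\alpha'<\alpha_0$, iteration gives $\mathcal{E}(U_0,r)\leq Cr^{1+\alpha'}$. Summing the differences of the optimal affine functions over dyadic radii, we obtain a single affine $\ell_0$, with bounded coefficients, such that $|U_0-\ell_0|\leq Cr^{1+\alpha'}$ in $D_r$. Together with \eqref{eq:tang}, this proves \eqref{eq:limit} for $\ell=\xi\cdot y_s+\ell_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:point}]
The hypotheses $(i)$ and $(ii)$ are preserved by parabolic dilations, by multiplication by positive constants, and by subtraction of affine functions. Indeed, these operations replace $F^\pm(M,\cdot)$ by $c^{-1}F^\pm(cM,\cdot)$ with $c>0$, which changes neither the ellipticity constants nor the average of $\beta$. So we may assume that $|u|\leq1$ and $A\leq\delta$.

Let $\ell_0=0$, and suppose that $|u-\ell_k|\leq\rho^{k(1+\alpha)}$ in $\C_{\rho^k}$. Then
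\[
\tilde u(x,t):=\rho^{-k(1+\alpha)}(u-\ell_k)(\rho^kx,\rho^{2k}t)
\]
satisfies the assumptions of Lemma~\ref{lem:improve}. Scaling back, we find an affine $\ell_{k+1}$ with $|u-\ell_{k+1}|\leq\rho^{(k+1)(1+\alpha)}$ in $\C_{\rho^{k+1}}$ and
\[
|(\ell_{k+1}-\ell_k)(0)|+\rho^k|\nabla(\ell_{k+1}-\ell_k)|\leq C_0\rho^{k(1+\alpha)}.
\]
The limit of the $\ell_k$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Let $X_0\in\C_{1/2}$ and $r\leq r_0$, and take $F^\pm$ from Definition~\ref{def:planar}. They vanish at $M=0$, because $F$ does. Let $\phi$ be given by (V2) in $\C_r(X_0)$, with $e=f$. Then $0\leq\phi\leq C[f]_\alpha r^{1+\alpha}$. By \eqref{eq:ell}, the functions $\uu:=u-\phi$ and $\bu:=u+\phi$ satisfy $F^+[\uu]\geq0\geq F^-[\bu]$.

Thus Proposition~\ref{prop:point}, rescaled to $\C_{r_0}(X_0)$, applies at $X_0$. Uniform pointwise $C^{1,\alpha}$ estimates at all points of $\C_{1/2}$ give the stated norm bound.
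\end{proof}

\section{Comparison principle and polyhedral junctions}\label{Sec:comp}

Cases $(a)$ and $(b)$ of Theorem~\ref{thm:comp} will follow from Proposition~\ref{prop:two}. For case $(c)$, we prove the following.

\begin{Proposition}\label{prop:poly}
Let $F(M,x)$ be constant in $x$ on each component of the complement of finitely many hyperplanes. Then $F$ has the comparison property, for both the parabolic and the elliptic equation.
\end{Proposition}

The reduction principle leaves only the case of an isolated vertex.

\begin{Lemma}[Removal of a vertex]\label{lem:vertex}
Let $d\geq3$. Let $G(N,z)$ be an elliptic operator in $\R^d$ that is constant in $z$ on each component of the complement of finitely many hyperplanes through the origin. If $G$ has the comparison property in $\R^d\setminus\{0\}$, then it has it in $\R^d$.
\end{Lemma}

\begin{proof}
The equation $G[u]=0$ is invariant under the dilations
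\[
u_s(z):=s^{-2}u(sz),\qquad s>0.
\]
For $a\in\R$, the operator $G-a$ satisfies the same hypotheses as $G$. By Remark~\ref{rem:cp}, it thus suffices to consider $U,V\in C(\overline B_1)$ with $G[U]\geq0\geq G[V]$ and $U\leq V$ on $\p B_1$, and to show that $U\leq V$. If this fails, the maximum principle in $B_1\setminus\{0\}$ gives $U(0)>V(0)$.

\medskip
\noindent\textbf{Step 1.} \emph{Reduction to two solutions.}

Let $G=G_i(N)$ on the open cones $P_i$, and let $K:=\max_i|G_i(0)|$. With $\theta_i:=(1-k\dist(z,P_i))_+$, set
\[
G^k(N,z):=\max_i\big\{\theta_i(z)G_i(N)+(1-\theta_i(z))(\Mm(N)-K)\big\}.
\]
Then $G^k\geq G$ a.e., with equality at distance larger than $1/k$ from the hyperplanes. Moreover,
\[
|G^k(N,z)-G^k(N,\tilde z)|\leq C_k|z-\tilde z|(1+|N|).
\]
For such uniformly elliptic operators, comparison holds and the Dirichlet problem is solvable \cite{IL}. (To apply that result, make the subsolution strict by adding a small multiple of $|z|^2$.) The solution of $G^k[u_k]=0$ with $u_k=U$ on $\p B_1$ therefore lies above $U$.

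The $u_k$ are equicontinuous on $\overline B_1$. By (V1), a subsequence converges to a solution $u\geq U$ of $G[u]=0$. Approximating $G$ from below in the same way, we obtain a solution $v\leq V$ with the same boundary values. In particular, $u(0)>v(0)$.

Subtract constants so that $u(0)=v(0)=0$. Then $w:=v-u$ belongs to $\mathcal{S}(0)$ in $B_1\setminus\{0\}$, vanishes at the origin, and is a positive constant on $\p B_1$. Hence $w>0$ in $B_1\setminus\{0\}$.

\medskip
\noindent\textbf{Step 2.} \emph{The solutions are no larger than their difference.}

Let $\mu(r):=\min_{\p B_r}w$. For $0<r\leq R\leq1/4$, we have
\begin{equation}\label{eq:mu}
\sup_{B_R}w\leq C\mu(R)\quad\text{and}\quad\mu(R)\leq C\,\frac Rr\,\mu(r).
\end{equation}
The first inequality follows from the Harnack inequality on $\p B_R$ and the maximum principle. For the second, let $|z|=r$ and consider the ball $B:=B_R(Rz/|z|)$, which does not contain the origin. The Harnack inequality and the Hopf barrier give $w\geq c\mu(R)\dist(\cdot,\p B)/R$ in $B$, and $\dist(z,\p B)=r$. In particular, $\mu(r)\geq cr$.

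Since $w>0$ on $\p B_{1/2}$, there is $s_0\in(1,2]$ such that
\begin{equation}\label{eq:slide}
u_s\leq v\quad\text{and}\quad u\leq v_s\qquad\text{ for } 1\leq s\leq s_0
\end{equation}
on $\p B_{1/2}$. Equality holds at the origin. By comparison in the punctured ball, \eqref{eq:slide} holds in $B_{1/2}$.

Write $\tilde u:=u/|z|^2$ and $\tilde w:=w/|z|^2$. For $s=s_0$, the two inequalities in \eqref{eq:slide} imply
\[
|\tilde u(s_0z)-\tilde u(z)|\leq\tilde w(z)+\tilde w(s_0z).
\]
Let $|z|=r\leq1/8$. We add these inequalities along the points $s_0^jz$, until the radius exceeds $1/8$. By \eqref{eq:mu},
\[
|\tilde u(z)|\leq C+C\,\frac{\mu(r)}{r^2}\sum_{j\geq0}s_0^{-j}\leq C\,\frac{\mu(r)}{r^2}.
\]
Using \eqref{eq:mu} once more, we conclude that
\begin{equation}\label{eq:growth}
\sup_{B_{Rr}}(|u|+|v|)\leq CR\,\mu(r)\quad\text{ for } 1\leq R\leq\frac1{8r}.
\end{equation}

\noindent\textbf{Step 3.} \emph{Blow-up and sliding.}

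The functions $u(r\,\cdot)/\mu(r)$ and $v(r\,\cdot)/\mu(r)$ satisfy the Pucci inequalities, also across the origin, with right-hand sides bounded by $Kr^2/\mu(r)\to0$. By \eqref{eq:growth} and the interior H\"older estimate, they converge along a sequence $r_k\to0$ to functions $\hat u,\hat v\in\mathcal{S}(0)$ in $\R^d$. These satisfy
\begin{equation}\label{eq:blow}
\hat u(0)=\hat v(0)=0,\qquad\hat u\leq\hat v,\qquad\min_{\p B_1}(\hat v-\hat u)=1,
\end{equation}
and grow at most linearly. In particular, $\hat u_s\to0$ pointwise as $s\to\infty$. Moreover, $\hat v-\hat u_s\in\mathcal{S}(0)$ in $\R^d\setminus\{0\}$ for every $s$, since this is true before the limit.

For small $r$, let
\[
s(r):=\sup\big\{s\in[1,\tfrac1{2r}]\,:\,u_{s'}\leq v\text{ in } B_r\text{ for all } s'\in[1,s]\big\}.
\]
As $r\downarrow0$, $s(r)$ increases to a limit $s_*\in[s_0,\infty]$. Therefore, $\hat u_s\leq\hat v$ in $\R^d$ for all $1\leq s<s_*$.

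If $s_*=\infty$, letting $s\to\infty$ gives $\hat v\geq0$. The strong maximum principle at the origin yields $\hat v\equiv0$. Then $\hat u\leq0$, and so $\hat u\equiv0$. This contradicts \eqref{eq:blow}.

If $s_*<\infty$, then for small $r$ the function $v-u_{s(r)}$ vanishes somewhere on $\p B_r$. Otherwise, comparison in the punctured ball would allow us to increase $s(r)$. In the limit, $\hat v-\hat u_{s_*}$ is nonnegative and vanishes at a point of $\p B_1$. By the strong maximum principle, $\hat v=\hat u_{s_*}$. Hence $\hat u\leq\hat u_{s_*}$, and by iteration $\hat u\leq\hat u_{s_*^j}$ for all $j$. Letting $j\to\infty$, we get $\hat u\leq0$, and so $\hat u\equiv0$. Then $\hat v\equiv0$, which again contradicts \eqref{eq:blow}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poly}]
The statement is local, so we may assume that all the hyperplanes pass through the origin. Let $d$ be the dimension of the span of their normals. We use induction on $d$, for all ambient dimensions at once. If $d\leq2$, we apply Proposition~\ref{prop:two} with $F_k^\pm=F$.

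Let $d\geq3$. Take for $z$ orthonormal coordinates on the span of the normals, and for $y$ all the other variables, including $t$. Each reduced operator is elliptic in $\R^d$, and is piecewise constant with respect to the same hyperplanes. The normals of the hyperplanes that contain a given point $z_0\neq0$ are orthogonal to $z_0$, so they span at most $d-1$ dimensions. By induction, the reduced operator has the comparison property in $\R^d\setminus\{0\}$. By Lemma~\ref{lem:vertex}, it has it in $\R^d$. Theorem~\ref{thm:red} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
By Propositions~\ref{prop:two} and \ref{prop:poly}, $F$ has the comparison property. This proves that $u-v\in\underline{\mathcal{S}}(0)$ if $f$ is constant. If $f$ is continuous, then $\Pp(u-v)\geq-\osc f$ in each small cylinder, and the same conclusion follows.

For $f\in L^p$, take continuous functions $f_j\to f$ in $L^p$. In a small cylinder, let $\phi_j$ be given by (V2) with $e=f-f_j$. Then $u-\phi_j$ is a subsolution and $v+\phi_j$ is a supersolution for the source $f_j$. Thus $u-v-2\phi_j\in\underline{\mathcal{S}}(0)$, and $\phi_j\to0$ uniformly. The last assertion is the maximum principle for $\underline{\mathcal{S}}(0)$.
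\end{proof}

\begin{Remark}\label{rem:point}
The invariance under dilations in Lemma~\ref{lem:vertex} cannot be dropped. In $B_1\subset\R^4$, consider the function of Safonov type
\[
u:=(x_1^2+x_2^2-x_3^2-x_4^2)|x|^{-7/4},\qquad\text{and let}\quad v:=u+\vep(|x|^{1/2}-1).
\]
Testing with vectors orthogonal to $x$ in the planes $\{x_3=x_4=0\}$ and $\{x_1=x_2=0\}$ shows that $D^2u(x)$ has eigenvalues of both signs, of size comparable to $|x|^{-7/4}$. So does $D^2v(x)$ for small $\vep$. The matrix $D^2(v-u)$ also has comparable eigenvalues of both signs. If $\Lambda/\lambda$ is large, the operator
\[
F(M,x):=\min\big\{\Mp(M),\ \Mp(M-D^2u(x)),\ \Mp(M-D^2v(x))\big\}
\]
therefore vanishes at $M=0$, $D^2u(x)$, and $D^2v(x)$. It is locally Lipschitz in $x$ away from the origin, where no test function can touch $u$ or $v$. So $u$ and $v$ are distinct solutions with the same boundary values.
\end{Remark}

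\section{Many interfaces: proof of Theorem~\ref{thm:layers}}\label{Sec:layers}

We first remove the jumps. Let $d_j$ be the parabolic distance to $\Gamma_j$, and let $\gamma\in C^{0,\alpha}(\Gamma_j)$. For $X,\tilde X\in\Gamma_j$, we have
\[
|\nu(X)\cdot(\tilde x-x)|\leq Cd_p(X,\tilde X)^{1+\alpha}.
\]
Hence Whitney's extension, carried out with parabolic cubes, gives a function $H\in C^{1,\alpha}$ that is smooth off $\Gamma_j$ and satisfies
\begin{equation}\label{eq:whitney}
\begin{gathered}
H=0\quad\text{and}\quad\nabla H=\gamma\nu\quad\text{ on } \Gamma_j,\\
\|H\|_{C^{1,\alpha}}+d_j^{1-\alpha}\big(|D^2H|+|\p_tH|\big)\leq C\|\gamma\|_{C^{0,\alpha}}\quad\text{ in }\C_1.
\end{gathered}
\end{equation}
Explicitly, $H=\sum_i\chi_i(X)\,\gamma(X_i)\nu(X_i)\cdot(x-x_i)$, where $\{\chi_i\}$ is a Whitney partition of unity and $X_i\in\Gamma_j$ is a point nearest to the $i$th cube.

Let $H_j$ be this function for $\gamma=g_j$, and let $\rho_j$ be the one for $\gamma=1$. Define
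\[
W:=\sum_{j=1}^mH_j\,\chi_{\{x_n>\psi_j\}}.
\]
The normal derivative of $W$ jumps by $g_j$ across $\Gamma_j$. The errors that $W$ creates in the equation are of order $d_j^{\alpha-1}$, which need not be in $L^{n+1}$. We absorb them with a barrier.

\begin{Lemma}[Barrier]\label{lem:barrier}
Let $b_j:=|\rho_j|^{1+\alpha}$. There are $c,d_0>0$, depending only on $n$, $\lambda$, $\Lambda$, $\alpha$, and $L$, such that
\[
\Pm b_j\geq c\,d_j^{\alpha-1}\quad\text{ in } \C_{3/4}\cap\{0<d_j<d_0\}.
\]
Moreover, $b_j$ is bounded in $C^{1,\alpha}$.
\end{Lemma}

\begin{proof}
By \eqref{eq:whitney}, if $d_0$ is small, then $|\rho_j|$ is comparable to $d_j$ and $|\nabla\rho_j|\geq1/2$ in this region. There,
\[
D^2b_j=\alpha(1+\alpha)|\rho_j|^{\alpha-1}\nabla\rho_j\otimes\nabla\rho_j+O(d_j^{2\alpha-1}),\qquad\p_tb_j=O(d_j^{2\alpha-1}).
\]
The first term dominates for small $d_0$. The last statement follows from $\rho_j\in C^{1,\alpha}$.
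\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:layers}]
Let $F:=F_j$ in $\Omega_j$, and fix any $A>[f]_\alpha+\sum_j\|g_j\|_{C^{0,\alpha}}$. We check the hypotheses of Proposition~\ref{prop:point} for $v:=u-W$ at a point $X_0\in\C_{1/2}$, at the scales $r\leq r_0$. Here $r_0$ is small, and depends only on the quantities listed in the theorem.

\medskip
\noindent\textbf{Step 1.} \emph{The operator $F$ is $\delta$-planar below the scale $r_0$.}

Suppose that $\Gamma_i$ and $\Gamma_j$, with $i<j$, both meet $\C_r(X_0)$. The function $\psi_j-\psi_i$ is nonnegative, bounded in $C^{1,\alpha}$, and at most $Cr$ at $(x_0',t_0)$. Its Taylor expansion at distance $r^{1/(1+\alpha)}$ then gives
\[
|\nabla'(\psi_j-\psi_i)(x_0',t_0)|\leq Cr^\tau,\qquad\tau:=\frac{\alpha}{1+\alpha}.
\]
Hence, after a rotation, each set $\Gamma_j\cap\C_r(X_0)$ is contained in a slab $\{|x_n-a_j|\leq Cr^{1+\tau}\}$.

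In these slabs, let $F^\pm:=\mathcal{M}^\pm$. Each of the remaining pieces of $\C_r(X_0)$ is convex and meets no interface, so it lies in a single layer $\Omega_j$. On such a piece, let $F^+(M)$ and $F^-(M)$ be the supremum and the infimum of $F_j(M,\cdot)$ over the piece. Then $F^\pm$ depend only on $(M,x_n)$, and $F^-\leq F\leq F^+$. Moreover, \eqref{eq:beta} holds with
\[
\fint_{\C_r(X_0)}\beta\leq Cmr^\tau+\omega(3r)\leq\delta,
\]
if $r_0$ is small.

\medskip
\noindent\textbf{Step 2.} \emph{Nearby subsolutions and supersolutions.}

Assume that $4r_0<d_0$, and let $J:=\{j:d_j(X_0)\leq2r_0\}$. For $j\notin J$, we have $d_j\geq r_0/2$ in $\C_{r_0}(X_0)$. Let $b$ be the function $|x|^2+\sum_{j\in J}b_j$ minus its first order Taylor polynomial in $x$ at $X_0$. Then $|b|\leq Cr^{1+\alpha}$ in $\C_r(X_0)$. Given $r\leq r_0$, set $\vep:=Ar^{1+\alpha}$ and
\[
\Theta:=C_1Ab+\vep\sum_{j\in J}|\rho_j|.
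\]
By \eqref{eq:whitney} and Lemma~\ref{lem:barrier}, if $C_1$ is large, then
\begin{equation}\label{eq:theta}
\Pm(\Theta\pm W)\geq0\quad\text{ in } \C_{r_0}(X_0)\setminus\textstyle\bigcup_j\Gamma_j.
\end{equation}

We claim that $F[v+\Theta]\geq-f$ in $\C_r(X_0)$. Inside the layers, this follows from (V1), \eqref{eq:ell}, and \eqref{eq:theta}. Suppose that a test function $\varphi$ touches $v+\Theta$ from above at a point of $\Gamma_j$. Since $p>n+2$, $\varphi$ is $C^1$ in $x$. Then $\varphi+W-\Theta$ touches $u$ from above, and its normal derivative jumps by $g_j-2\vep<g_j$. This contradicts the transmission condition, so there is no such $\varphi$, and the claim follows. In the same way, $F[v-\Theta]\leq-f$.

Let $\phi$ be given by (V2) in $\C_r(X_0)$, with $e=f$. The functions
\[
\uu:=v+\Theta-\phi\quad\text{and}\quad\bu:=v-\Theta+\phi
\]
satisfy $F^+[\uu]\geq0\geq F^-[\bu]$, and they differ from $v$ by at most $CAr^{1+\alpha}$ in $\C_r(X_0)$.

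\medskip
\noindent\textbf{Step 3.} \emph{The estimate.}

Proposition~\ref{prop:point} now applies at every $X_0\in\C_{1/2}$, and gives
\[
\|v\|_{C^{1,\alpha}(\overline\C_{1/2})}\leq C\big(\|u\|_{L^\infty(\C_1)}+A\big).
\]
In $\Omega_j$, the function $u$ coincides with $u_j:=v+H_1+\dots+H_j$. The estimate follows from \eqref{eq:whitney}. None of the constants involves a lower bound for $\psi_{j+1}-\psi_j$.

\medskip
\noindent\textbf{Step 4.} \emph{Uniqueness.}

Let the $F_j$ be independent of $X$, and let $w$ be the difference of two solutions. By Step~3, applied in small cylinders, $w$ is $C^1$ in $x$ across the interfaces. By Theorem~\ref{thm:comp}, $w\in\mathcal{S}(0)$ in each layer.

Near a point of $\Gamma_j$, consider $w+\vep(|\rho_j|+Cb_j)$ for $\vep>0$. If $C$ is large, this function belongs to $\underline{\mathcal{S}}(0)$ off $\Gamma_j$, by \eqref{eq:whitney} and Lemma~\ref{lem:barrier}. It has a convex corner along $\Gamma_j$, so no smooth function touches it from above there. Letting $\vep\to0$, we see that $w\in\underline{\mathcal{S}}(0)$ in $\C_1$. The same holds for $-w$, and the maximum principle concludes the proof.
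\end{proof}

\begin{Remark}
Consider fixed flat interfaces $\{x_n=a_j\}$, operators $F_j(M)$, and the law $\sigma_ju_{x_n}^+=\sigma_{j-1}u_{x_n}^-$ with constants $\sigma_j>0$. Let $\sigma:=\sigma_j$ in $\Omega_j$. The change of variable $s=\int dx_n/\sigma$ turns this problem into \eqref{eq:trans} with $g_j=0$, and so, as in Step~2, into \eqref{eq:main} with an operator $F(M,s)$. By Theorem~\ref{thm:reg}, $\nabla'u$ and $\sigma u_{x_n}$ are H\"older continuous. The bounds depend on $\min\sigma_j$ and $\max\sigma_j$, but not on the number or the positions of the interfaces. We have not treated this law on curved interfaces, nor polyhedral partitions that move in time.
\end{Remark}

\end{document}
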